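\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amstext,mathrsfs}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\Aut}{{\operatorname{Aut}}}
\newcommand{\id}{{\operatorname{id}}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Failure of the closing lemma]{Failure of the closing lemma for automorphisms \\ of Stein manifolds with the density property}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the closing lemma is false for holomorphic automorphisms of $\C^n$, $n\geq 2$, and of every Stein manifold with the density property.  It fails at each automorphism in a dense open set.  The non-wandering set of such an automorphism contains a piece of a Levi-flat real hypersurface, with a neighbourhood in which no nearby automorphism has a periodic point.  Hence periodic points are not dense in the non-wandering set of a generic automorphism.  We also show that the closure of the set of saddle periodic points is generically nowhere dense in the Julia set.  This answers questions of Arosio and L\'arusson and shows that their tameness hypothesis cannot be removed from the closing lemma of Forn\ae ss and Sibony.  The main tool is a holomorphic map that contains a copy of itself in which every small perturbation of the map is reduced.
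\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}
\label{sec:intro}

\noindent
Let $X$ be a Stein manifold with the density property.  This means that the complete holomorphic vector fields on $X$ generate a dense subalgebra of the Lie algebra of all holomorphic vector fields.  The dimension $n$ of $X$ is then at least $2$.  Examples are $\C^n$ and most linear algebraic groups; see \cite[Chapter 4]{Forstneric2017}.  We give $\Aut\,X$ the compact-open topology.

The {\it closing lemma} for automorphisms of $X$ is the assertion that any non-wandering point of an automorphism can be made periodic by an arbitrarily small perturbation.  Forn\ae ss and Sibony stated it for $\C^n$ in \cite[Theorem 5.1]{FS1997}.  Arosio and L\'arusson \cite{AL2020} found a step in the proof that they could justify only for what they called tame points, and they proved the closing lemma at such points for every $X$.  In \cite{AL2023} they showed that the non-wandering set $\Omega_f$ of a generic automorphism $f$ consists of the Julia set $J_f$ and the attracting and repelling cycles.  They also identified the tame part of $J_f$ with the closure $J_f^*$ of the set of saddle periodic points, on which $f$ is chaotic.  They left open whether the closing lemma holds, whether periodic points are generically dense in $\Omega_f$, and whether generically $J_f^*=J_f$.

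The answer to all three questions is no, for every $X$.  The notation in the following theorem is recalled at the end of this section.

\begin{theorem}  \label{t:main}
Let $X$ be a Stein manifold with the density property.  For each $f$ in a dense open subset of $\Aut\,X$, there are a neighbourhood $V$ of $f$, an open set $U\subset X$, and a compact set $K\subset X$, such that every $g\in V$ admits a holomorphic submersion $u:U\to\C$ with the following properties.
\begin{enumerate}
\item[(a)]  $\Omega_g\cap U=J_g\cap U=\{\Re u=0\}$, and this set is not empty.
\item[(b)]  If $\Re u(x)\leq 0$, then $g^k(x)\in K\setminus U$ for all $k\geq 1$.  If $\Re u(x)\geq 0$, then $g^{-k}(x)\in K\setminus U$ for all $k\geq 1$.  In particular, $g$ has no periodic point in $U$.
\end{enumerate}
Furthermore:
\begin{enumerate}
\item[(c)]  For a generic automorphism $f$ of $X$, $J_f^*$ is nowhere dense in $J_f$.
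\end{enumerate}
\end{theorem}

\begin{remark}
(1)  The theorem shows that \cite[Theorem 5.1]{FS1997} is not true as stated, already for $\C^2$.  The tameness hypothesis added in \cite{AL2020} is needed.

(2)  The closing lemma holds for $C^1$ diffeomorphisms \cite{Pugh1967} and for holomorphic endomorphisms of $\C^n$ \cite{FS1997}.  Counterexamples are known in other settings, such as flows on a punctured torus \cite{Gutierrez1987} and Hamiltonian flows on certain symplectic tori \cite{Herman1991}.  Theorem \ref{t:main} does not depend on the topology of $X$, and the perturbations are not required to preserve any structure.

(3)  The proof has two parts.  In Sections \ref{sec:gates}--\ref{sec:infinite} we show that an infinite system of holomorphic maps, described by an algorithm, can be reproduced inside a compact set by every automorphism in a dense open subset of $\Aut\,X$, with errors that decay at any prescribed computable rate (Theorem \ref{t:realisation}).  The key is an attracting fixed point of a renormalisation operator.  In Section \ref{sec:hypersurface} we construct an infinite system in which the forward orbits of one half of a box, and the backward orbits of the other half, never return.  A perturbation could be expected to open a gap between the two halves.  The orbits prevent this by evaluating the mismatch with a Cauchy integral and subtracting it, at infinitely many stages.

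(4)  Several ideas come from elsewhere.  The representation of Turing machines by piecewise affine maps is due to Moore \cite{Moore1991}, and we use the results on reversible computation in \cite{Bennett1973, LMT2000}.  Achieving reliability through a hierarchy of self-simulations is the method of G\'acs for cellular automata \cite{Gacs1986}.  Robust simulation of Turing machines by analytic maps is known on unbounded domains; see \cite{GZ2021}.  Averaging errors over a finite group is standard in quantum control \cite{VKL1999}, and Bouland and Giurgic\u a-Tiron \cite{BG2021} use it to build accurate inverses from inaccurate gates.  Our counters use Prouhet's sets with equal power sums \cite{Wright1959}.  Section \ref{sec:hypersurface} is modelled on the proof of Cartan's splitting lemma.
\end{remark}

We use the following notation.
\begin{itemize}
\item  $\Omega_f$ is the set of points each of whose neighbourhoods meets one of its own forward images under $f$.
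\item  $J_f^+$ and $J_f^-$ are the sets of points near which the forward and backward iterates of $f$, respectively, fail to be normal (convergence to infinity is allowed), and $J_f=J_f^+\cap J_f^-$.  The sets $J_f$ and $J_f^*$ do not change when $f$ is replaced by an iterate.
\item  $\C^n$ carries the maximum norm and the standard basis $\ee_1,\ldots,\ee_n$.  We write $\partial_i=\partial/\partial x_i$.
\item  $F^*e=(dF)^{-1}(e\circ F)$ is the pullback of a vector field $e$ by a map $F$.
\item  $\mu(x)=(x_1/(1-x_1),x_2,\ldots,x_n)$ is the time-$1$ map of $x_1^2\partial_1$.
\end{itemize}

\section{Preliminaries on networks}
\label{sec:networks}

\noindent
A {\it network} is a directed graph in which each edge $a$ has a compact {\it domain} $K_a\subset\C^n$ and a {\it label} $F_a$, an injective holomorphic map from a neighbourhood of $K_a$ to $\C^n$.  We think of each vertex as a copy of $\C^n$.  Paths are read from left to right, so $w=a_1\cdots a_k$ has the label $F_w=F_{a_k}\circ\cdots\circ F_{a_1}$, defined at the points whose successive images lie in the successive domains.  A {\it perturbation} replaces each $F_a$ by a map $G_a$, continuous on $K_a$ and holomorphic in its interior.  Its size on $a$ is $\sup_{K_a}\|G_a-F_a\|$.  An {\it $\epsilon$-perturbation} has size less than $\epsilon$ on every edge.

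A (perturbed) network $G$ {\it induces} another one, $G'$, if each vertex $v$ of $G'$ is assigned a vertex of $G$ and an injective holomorphic map $h_v$, its {\it chart}, and each edge $a:v\to v'$ of $G'$ is assigned a nonempty path $w$ between the corresponding vertices, such that
\[ G_w\circ h_v=h_{v'}\circ G'_a \quad\textrm{on } K_a. \]
This relation is transitive.  We call $v$ {\it exposed} if the vertex assigned to it is not assigned to any other vertex and is not an interior vertex of any assigned path.

We distinguish three sorts of edges labelled by the identity: {\it links}, {\it branches}, and {\it merges}.  Branches and merges are called {\it tests}.  A test has a sign $\pm$, and its domain lies in the half-space $\pm\Re x_1>0$.  A {\it flowchart} is a network in which each vertex has at most one outgoing edge or two outgoing branches of opposite signs, and at most one incoming edge or two incoming merges of opposite signs.  A {\it machine} is a finite flowchart whose domains are polydiscs and whose labels are affine or equal to $\mu^{\pm1}$.

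A finite family of compact sets is {\it separable} if it has at most one member or, recursively, if a real hyperplane that misses all its members divides it into two nonempty separable families.  By Kallin's lemma, the union of a separable family of polynomially convex sets is polynomially convex.

Let $G$ be a perturbation of a machine, and let $B$ be a closed ball whose interior contains all domains and their images.  An automorphism $f$ of $X$ {\it contains} $G$ if there are holomorphic embeddings $\psi_v:B\to X$ with disjoint images such that $f\circ\psi_v=\psi_{v'}\circ G_a$ on $K_a$ for each edge $a:v\to v'$.

\begin{lemma}  \label{l:implant}
Let $F$ be a machine and $\epsilon>0$.  The set $\mathscr U$ of automorphisms of $X$ that contain an $\epsilon$-perturbation of $F$ is open and dense.  Moreover, suppose that $f\in\Aut\,X$ has a cycle of length $k$ that leaves a holomorphically convex compact set $K$.  Then $f$ can be approximated on $K$ by automorphisms $g$ with $g^k\in\mathscr U$, the sets $\psi_v(B)$ lying as close as we wish to a given point of the cycle.
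\end{lemma}

\begin{proof}
Openness is clear, and the same $\psi_v$ serve for all nearby automorphisms.

Place copies of $B$, one for each vertex, far apart along a real line in $\C^n$.  The domains then form a separable family of convex sets, and so do their images.  Each label is a limit of automorphisms of $\C^n$ on its domain \cite{AL1992}.  By \cite[Theorem 2.3]{FR1993}, automorphisms given on finitely many disjoint star-shaped compact sets, with disjoint images, can be approximated by a single automorphism if both unions are polynomially convex.  So some $\Phi\in\Aut\,\C^n$ contains an $\epsilon$-perturbation of $F$, inside a large ball $B'$.

Take coordinates centred at a point $x_0\notin K$ of the cycle and let $A=d_{x_0}f^k$.  Join the identity to $A^{-1}\circ\Phi$ by a path in $\Aut\,\C^n$.  After we rescale the coordinates, the images of $B'$ along this path lie in an arbitrarily small ball about $x_0$.  Extend this isotopy of $B'$ by the identity near $K$ and near the other points of the cycle.  We get an isotopy of Runge sets, starting at the inclusion.  By the Anders\'en-Lempert theorem \cite[Theorem 4.10.5]{Forstneric2017}, its final map is a limit of automorphisms $h$ of $X$.  If $g=f\circ h$, then $g^k$ is close to $\Phi$ on $B'$ in the rescaled coordinates.  An inverse iterate of $g$ moves the embeddings to any other point of the cycle.

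Finally, automorphisms with a fixed point outside a given compact set are dense \cite[Lemma 5]{AL2023}, so $\mathscr U$ is dense.
\end{proof}

Infinitesimal perturbations are described by vector fields $e_a$ on the domains, which we call {\it errors}.  If each $F_a$ is changed by $t\,dF_a(e_a)$, then to first order $F_w$ is changed by $t\,dF_w(e_w)$, where
\begin{equation}  \label{e:cocycle}
e_{ww'}=e_w+F_w^*e_{w'}.
\end{equation}
Changes of coordinates at the vertices produce the errors $e_a=\xi_v-F_a^*\xi_{v'}$ for $a:v\to v'$.  We call these {\it coboundaries}.  The same formula then holds for paths.

\section{Gates and stacks}
\label{sec:gates}

\noindent
The {\it basic gates} are the maps that multiply one coordinate by $2$ or $\sqrt{-1}$, add one coordinate to another, or add $1$ to a coordinate, and their inverses.  Their products include all permutations of the coordinates, and all translations and linear shears with coefficients in $\Z[\frac12,\sqrt{-1}]$.

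Given an integer $d\geq 3$ and a large integer $N$, put
\[ \kappa=2^{-N}, \qquad q=(2^d+n)!, \qquad M(x)=\big(x_1/(1-\kappa x_1),x_2,\ldots,x_n\big), \]
and let $\zeta$ be a primitive root of unity of order $2^d$.  The {\it gates} are the basic gates, the multiplications of one coordinate by $q^{\pm1}$ or $\zeta^{\pm1}$, and $M^{\pm1}$.  Note that $\mu=M^{2^N}$.

Until the end of Section \ref{sec:self}, $C$ denotes a constant independent of $N$, and {\it $c$ denotes a constant independent of both $N$ and $d$}.  Both may change from line to line.  Let $\bb=\ee_1+\ee_2$ and $B(R)=\{\|x\|\leq R\}$.  For a gate or link $a$, put $B_a(R)=B(R)$.  For a test $a$ of sign $\pm$, put
\[ B_a(R)=\{\|x\mp\bb\|\leq\kappa R\}. \]
The next lemma reduces any test to a test on such a small set.

\begin{lemma}  \label{l:Q}
Let $K\subset\{\Re x_1\neq 0\}$ be compact.  There is a product $Q$ of basic gates and copies of $\mu$ such that $Q^k\to\pm\bb$ uniformly and exponentially fast on $K\cap\{\pm\Re x_1>0\}$.  When $\mu$ is written as $M^{2^N}$, all intermediate points stay in a bounded set independent of $k$ and $N$.
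\end{lemma}

\begin{proof}
The map $z\mapsto -1/z$ is the composition of $z+1$, $z/(1-z)$, and $z+1$, and the flow of $z^2\partial_z$ has no poles off the real axis.  Taking $z=\sqrt{-1}\,x_1$, we obtain the inversion $x_1\mapsto 1/x_1$ on $\{\Re x_1\neq0\}$.  Conjugating a linear shear by it, we can add $1/(2x_1)$ to $x_2$.  So if $t$ is a negative power of $2$, we can take
\[ Q(x)=\big(\tfrac12(x_1+1/x_1)+t(x_2-x_1),\ x_1,\ x_3/2,\ldots,x_n/2\big). \]
This map is odd and fixes $\bb$.  Choose $r<1$ such that the disc $\Delta=\{|z-1|\leq r|z+1|\}$ contains the first coordinates of $K\cap\{\Re x_1>0\}$.  The function $\frac12(z+1/z)$ squares $(z-1)/(z+1)$, so it maps $\Delta$ into its interior.  Hence, for small $t$, the first two coordinates lie in $\Delta^2$ after one step, and the second iterate maps $\Delta^2$ into its interior.  The Schwarz lemma completes the proof.
\end{proof}

We now recall how machines compute.  For a string $\sigma=\sigma(1)\cdots\sigma(k)$ of digits $\pm1$, let $|\sigma|=k$ and $[\sigma]=\sum\sigma(i)8^{1-i}$.  Two {\it stacks} $\sigma_1,\sigma_2$, written top first, and a {\it register} $y\in B(1/8)$ are represented by the point $x$ with
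\begin{equation}  \label{e:stacks}
x_i=[\sigma_i]+8^{-|\sigma_i|}y_i \quad (i=1,2), \qquad x_i=y_i \quad (i>2).
\end{equation}
Pushing and popping a digit are products of basic gates.  Comparing $\Re x_i$ with $\pm\frac12$ reveals whether $\sigma_i$ is empty and, if not, its top digit.  These comparisons are tests, conjugated by basic gates.  We store the two halves of a tape in the stacks, with tape symbols coded by blocks of digits.  A Turing machine that is {\it reversible}, meaning that its rules have disjoint domains and disjoint ranges, then becomes a machine in our sense.  It leaves $y$ unchanged.

We use the following result \cite{Bennett1973, LMT2000}.  Given algorithms for two functions $\alpha$, $\beta$ on strings, there is a reversible Turing machine that converts $\sigma$ to $(\sigma,\alpha(\sigma))$ and then to $\alpha(\sigma)$ whenever $\beta(\alpha(\sigma))=\sigma$.  It keeps $\sigma$ during the first phase and $\alpha(\sigma)$ during the second.  It uses at most a constant times the space used by the two algorithms.

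The {\it elementary operations} on $y$ are the linear gates, addition of $\pm\frac1{32}$ to a coordinate, $\mu^{\pm1}$, and the tests on $|y_1\mp\frac1{16}|\leq\frac1{32}$.  We only apply them when $y\in B(1/10)$ before and after.  A machine performs an operation that reads $y_i$ by first emptying the $i^\textrm{th}$ stack, if there is one, onto the other stack.  To add $y_i$ to $y_k$, it divides $y_i$ by $8$ once for each digit above $y_k$, adds $x_i$ to $x_k$, and multiplies back.  We choose the domains of the edges so that all points that occur stay a fixed distance from their boundaries.  For $\mu^{\pm1}$ we take $|x_1|\leq\frac12$.

\begin{lemma}  \label{l:elementary}
In the coordinate $y=\kappa x$, every gate or test $a$ is a product of $O(N)$ elementary operations on $B_a(1/(C\kappa))$.
\end{lemma}

\begin{proof}
Linear gates are unchanged and $M$ becomes $\mu$.  For a test, double $y_1$ a total of $N-4$ times, test, and halve again.  Adding $\kappa$ to $y_k$ is the commutator of adding $\frac1{32}$ to $y_i$ and adding $32\kappa y_i$ to $y_k$.  The latter is done by halving $y_i$ a total of $N-5$ times, adding, and doubling again.
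\end{proof}

Suppose that the vertices of a flowchart of elementary operations are named by strings, and that the neighbours of a vertex can be computed from its name.  Then a single machine executes the flowchart.  At its {\it base vertex}, the stacks hold the name of the current vertex, with a header recording the incoming and outgoing operations.  The machine reads the outgoing operation, performs it, and replaces the name by the next one.  (For a merge, it replaces the name first.)  It then returns to the base vertex, merging the various cases according to the incoming operation in the new header.

\section{Cancellation of errors}
\label{sec:errors}

\noindent
A {\it gate graph} has, at each vertex, one closed edge for each gate.  Its other edges are links and tests.  Each edge $a$ has a reverse $\bar a$ with the inverse label, the reverse of a branch being a merge.  The errors of $a$ and $\bar a$ are unrelated, and so are the errors of the same gate at different vertices.  The {\it kind} of an edge says which gate it is, or that it is a link, or that it is a branch or merge of a given sign.

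A {\it word} is a path, depending on $N$, given by a fixed expression formed by concatenating and by taking powers with exponents $N$ and $2^{N-1}$.  A path is {\it moderate} if its length is at most $C\kappa^{-c}$ and, for $1\leq R\leq 1/(C\kappa)$, each initial segment maps $B(R)$ into $B_a(CR)$, where $a$ is the next edge, with inverse derivative bounded by $C\kappa^{-c}$.  For a path that replaces a test $a_0$, we start from $B_{a_0}(R)$ instead.

A vector field attached to an edge $a$ is {\it moderate} if it is holomorphic and bounded by $C\kappa^{-c}$ on $B_a(1/(C\kappa))$.  It is {\it negligible} if it is $O(\kappa^{d-c})$ on $B_a(R)$ for each fixed $R$.  By \eqref{e:cocycle}, if the errors of the edges are moderate, so is the error of a moderate path.

\begin{proposition}  \label{p:words}
For each edge $a:v\to v'$ of a gate graph, there is a moderate word $W(a)$ from $v$ to $v'$ with label $F_a$, such that the following hold.
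\begin{enumerate}
\item[(a)]  $W(a)$ is formed from $a$, $\bar a$, and the gates at $v$ and $v'$, by an expression that depends only on $d$ and the kind of $a$.  It begins with $a$ if $a$ is a branch and ends with $a$ if $a$ is a merge.
\item[(b)]  For moderate errors, there are moderate fields $\xi_v$, depending linearly on the errors, such that $e_{W(a)}-(\xi_v-F_a^*\xi_{v'})$ is negligible for every $a$.
\end{enumerate}
The constants do not depend on the graph.
\end{proposition}

\begin{proof}
We compute with moderate fields modulo negligible ones.  By the Cauchy estimates, every field is then the sum of its homogeneous parts $\pi_ke$ of degree $k=0,\ldots,d$.  We use the same symbol for a word and its label.  Let $T_i$ be translation by $\ee_i$, let $D$ be multiplication by $2$, let $D_i$ double $x_i$ only, and let $Z=D^{-N}$.  A {\it loop} is a moderate closed word labelled by the identity.  Tests are left aside until Step 6.

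\smallskip\noindent
{\it Step 1.  Inverses.}  Let $H$ be the finite group generated by the permutations of the coordinates and the multiplications of one coordinate by $\zeta$.  Let $\Pi=\sum_{h\in H}h^*$ and $E=\sum x_i\partial_i$.  The only $H$-invariant fields of degree at most $d$ are the multiples of $E$, so
\[ \Pi e=\frac{|H|}{n}\,(\operatorname{div}e)(0)\,E. \]
Let $t=\frac n2(1+1/|H|)\in\Z[1/q]$.  Then $\tau=T_1^t\circ Z\circ M$ is the label of a word.  We have
\begin{equation}  \label{e:M}
M^*\partial_1=(1-\kappa x_1)^2\partial_1,
\end{equation}
so $\tau^*E=M^*(E+t\kappa^{-1}\partial_1)$ has divergence $n-2t=-n/|H|$ at $0$.  Hence $\Pi\tau^*\Pi=-\Pi$, and
\[ \sum_{h\neq 1}h^*+\Pi\tau^*\Pi=-1. \]
The left side is a sum $\sum g_i^*$ over a finite list of words.  For a loop $w$, let $\Phi(w)$ be the product of the loops $g_iw\bar g_i$, where $\bar g_i$ is the reversed word.  Let $w_0$ be the product of the loops $g_i\bar g_i$.  By \eqref{e:cocycle}, $e_{\Phi(w)}=-e_w+e_{w_0}$.  Therefore
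\[ e_{\Phi(ww_0)}=-e_w. \]
Choose one edge $a$ from each reverse pair and define $a^{-1}=\bar a\,\Phi(a\bar aw_0)$.  Then $aa^{-1}$ and $a^{-1}a$ have zero error.  From now on all words are written in the letters $a^{\pm1}$, so they can be inverted.

Call a field, depending linearly on the errors, {\it removable} at a vertex if it is the error of a fixed loop at that vertex.  Write $e\equiv e'$ if $e-e'$ is removable.  Removable fields form a group.  By conjugating loops, we see that they are preserved by pullback along gates and links.  Any fixed number of these operations leaves $c$ unchanged.  We can also apply $Z^*$, and multiply by $\kappa^{-1}$ by repeating a loop.  These two operations increase $c$, and we only use them to a depth independent of $d$.  If a word has removable error, then prefixing a loop gives a {\it corrected} word with the same label and zero error.

\smallskip\noindent
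{\it Step 2.  If $e$ is removable, then so are $\pi_1e$ and $t\pi_ke$ for $k\neq 1$, $t\in\Z[1/q]$.}  The operator $D^*$ acts in degree $k$ as $2^{k-1}$.  So the product of the operators $2D^*-2^i$, $0\leq i\leq d$, $i\neq k$, is $\pi_k$ times an integer whose prime factors divide $q$.  Pullback by the homotheties $q^{\pm1}$ multiplies degree $k$ by $q^{\pm(k-1)}$, so for $k\neq 1$ we can divide by any power of $q$.  Finally, $\pi_1=1-\sum_{k\neq1}\pi_k$.

\smallskip\noindent
{\it Step 3.  Coefficients.}  Call a scalar $\gamma$ removable if $\gamma\partial_1$ is.  We claim that $\kappa\gamma$ is then removable, and that a field of degree at most $2$ is removable if and only if its coefficients are.

The coefficients of a removable field of degree at most $2$ are extracted by the operators $T_i^*-1$, sign changes, permutations, and Step 2.  If $\gamma$ is removable, then by \eqref{e:M} so are $\kappa\gamma x_1\partial_1$ and $\kappa^2\gamma x_1^2\partial_1$.  Hence so are $\kappa\gamma$, $\gamma x_1\partial_1$, and $\gamma x_1^2\partial_1$.  The images of $x_1\partial_1$ and $x_1^2\partial_1$ under $\mathrm{GL}_n(\Z)$ span the linear and quadratic monomial fields over $\Z[\frac12]$, so the claim follows.

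\smallskip\noindent
{\it Step 4.  Affine gates and links.}  Subtracting a coboundary does not change the errors of loops.  Since $1-D^*$ is invertible in degrees other than $1$, we may subtract one so that $e_D=Ax$ is linear at each vertex.  The words $T_iD$ and $DT_iT_i$ have the same label, so
\[ \big(D^*(1+T_i^*)-1\big)e_{T_i}\equiv (T_i^*-1)e_D=A\ee_i. \]
The operator on the left multiplies degree $k$ by $2^k-1$, up to terms of lower degree.  By descending induction and Step 2, $\pi_ke_{T_i}\equiv 0$ for $k\geq1$.  The operator annihilates constants, so $A\ee_i\equiv 0$, and $e_D\equiv0$ by Step 3.  The coboundary of a suitable linear field cancels the constants $\pi_0e_{T_i}$ and does not affect $e_D$.  We subtract it as well.  This completes the choice of $\xi$, and now $e_D\equiv e_{T_i}\equiv0$.

Let $a$ be a link or a linear gate with integer matrix.  Then $a$ commutes with $D$ and conjugates $T_i$ to an integer translation.  So $(D^*-1)e_a\equiv 0$ and $(T_i^*-1)e_a\equiv0$.  The first relation gives $e_a\equiv\pi_1e_a$.  The second shows that the coefficients of $\pi_1e_a$ are removable.  Thus $e_a\equiv0$.

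If $a$ multiplies a coordinate by $\zeta$ or $\sqrt{-1}$, then it commutes with $D$ and all $D_i$.  So $e_a$ is equivalent to a diagonal linear field.  The relation $a^{2^d}=\id$ now gives $2^de_a\equiv0$, and $e_a\equiv0$ by Steps 2 and 3.

\smallskip\noindent
{\it Step 5.  The gate $M$.}  The words $DM$ and $MMD$ have the same label, so
\[ Le_M\equiv0, \qquad L=D^*-1-M^*. \]
The operator $L$ multiplies degree $k$ by $2^{k-1}-2$, up to terms of higher degree.  Hence $\pi_0e_M\equiv\pi_1e_M\equiv0$.  For $i\geq 2$, $M$ commutes with $D_i$.  So all coefficients of $\pi_2e_M$ are removable, except perhaps those of $x_1^2\partial_1$ and $x_1x_i\partial_i$.  Also, $M$ commutes with $T_i$, and on polynomials of degree at most $d$, the operator $d!\,\partial/\partial x_i=d!\log T_i^*$ is an integer polynomial in $T_i^*-1$ without constant term.  So $d!\,\partial e_M/\partial x_i\equiv0$, and the coefficient of $x_1x_i\partial_i$ is removable.  Since $L(x_1^2\partial_1)=0$, ascending induction on the degree continues and gives $e_M\equiv\gamma x_1^2\partial_1$ for some $\gamma$.

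Choose a word $\tilde M$ with label $M$ and error $\gamma x_1^2\partial_1$.  We use the identity
\[ \frac{z-1}{1-(z-1)}=\frac14\cdot\frac{z}{1-z/2}-\frac12. \]
Let $A'$ be the map $x_1\mapsto x_1/4-1/2$.  With corrected affine gates, the words $w_1=T_1^{-1}\tilde M^{2^N}$ and $w_2=\tilde M^{2^{N-1}}A'$ have the same label.  On $B(1/2)$ their intermediate points are bounded, and their errors are $\kappa^{-1}\gamma(x_1-1)^2\partial_1$ and $\frac12\kappa^{-1}\gamma x_1^2\partial_1$.  So $Zw_1w_2^{-1}Z^{-1}$ is a loop whose error has constant term $\kappa^{-2}\gamma\partial_1$.  By Step 3, $\gamma$ is removable and $e_M\equiv0$.

For gates and links, we let $W(a)$ be the corrected word and $W(\bar a)$ its inverse.

\smallskip\noindent
{\it Step 6.  Tests.}  Let $a$ be a test of sign $\pm$, and let $g$ be a product of corrected gates with label $x\mapsto\pm\bb+\kappa x$.  The words $gag^{-1}$ and $g\bar ag^{-1}$ are moderate and labelled by the identity.  Steps 1 and 4 apply to them as to a pair of links.  So at either end of $a$ there is a loop $w$ with $e_w=-g^*e_a$.  We take $W(a)=a\,g^{-1}wg$ for a branch and $W(a)=g^{-1}wg\,a$ for a merge.
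\end{proof}

\section{Self-simulation}
\label{sec:self}

\noindent
A machine that follows the word $W(a)$ must keep its place with a counter, and handling the counter creates new errors.  We will use two counters, each of which cancels the errors made in handling the other.  First we describe how to add one counter.

Let $\F$ be a flowchart of gates, links, and tests.  The {\it type} of a vertex consists of the kinds of its incoming and outgoing edges, without the signs of outgoing branches and incoming merges.  Form a gate graph on the same vertices by turning each gate edge into a link and then adding the reverse edges and the closed gate edges.  Each edge of this graph is specified at its initial vertex by a {\it command}: apply a given gate, move forwards, or move backwards.  (The sign of a branch is decided by the point to which it is applied.)  A gate edge of $\F$ corresponds to a gate followed by a link, so Proposition \ref{p:words} gives a word $W(a)$ for every edge $a$ of $\F$.

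Number the positions in these words, for all kinds together, by $l=0,\ldots,L-1$, where $L\leq C\kappa^{-c}$.  The first positions of the two branch words share a number, and so do the last positions of the two merge words.

Fix $p\geq1$.  From now on $c$ may depend on $p$.  Choose positive integers $k_\pm\leq 2(L+1)^p$ with $k_+(L+1)^p-k_-L^p=1$.  Let $S_l^+$ be the set of tuples $(+,i,t_0,\ldots,t_p)$ with $1\leq i\leq k_+$, $t_0,\ldots,t_p\in\Z/(L+1)$, and $\sum t_\nu=l$.  Define $S_l^-$ likewise with $k_-$ and $\Z/L$.  We write the tuples as strings, with entries in fixed places.  These sets are disjoint, $|S_l^+|=|S_l^-|+1$, and
\begin{equation}  \label{e:Prouhet}
\sum_{s\in S_l^\pm}[s]^k \textrm{ is independent of } l \textrm{ for } 0\leq k\leq p.
\end{equation}
Indeed, $[s]^k$ is a sum of terms that each involve at most $p$ of the $t_\nu$, and any $p$ of them are uniformly distributed.

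We define a new flowchart $\F^\sharp$.  A vertex consists of a vertex $v$ of $\F$, a counter $s$, one of four phases, and a command or a blank.  Each edge $a$ of $\F$ is replaced by a path $a^\sharp$ as follows.  The letter $b$ at position $l$ of $W(a)$ is expanded to $b\bar bb\cdots\bar bb$.  The copies of $b$ are indexed in lexicographic order by $S_l^+$, and those of $\bar b$ by $S_l^-$.  The copy with index $s$ becomes four edges, which
\begin{enumerate}
\item write its command,
\item execute the command,
\item erase the command,
\item replace $s$ by the next index.
\end{enumerate}
All but the second are links.  After the last index of $a$ comes the first index of the edges leaving its endpoint.  If no edge leaves, we use a special index and one more link that writes the command {\it stop}.  Symmetrically, a vertex of $\F$ with no incoming edge gives rise to a {\it start} vertex.

By Proposition \ref{p:words}(a) and our numbering, two paths separate only at a pair of branches and join only at a pair of merges.  So $\F^\sharp$ is a flowchart.  The paths $a^\sharp$ are moderate.  We will need the following property of the construction.
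\begin{itemize}
\item[($*$)]  The type of a vertex of $\F^\sharp$ is determined by the phase, the command, and the type of $v$.  Edge (2) does not involve $s$.  The other three edges, followed in either direction, involve $v$ only through its type.
\end{itemize}

Say that errors on $\F^\sharp$ are {\it polynomial in the counter} if an edge along which the counter goes from $s$ to $s'$ (possibly $s'=s$) has error $e^-([s])+e^+([s'])$.  Here $e^\pm$ are polynomials of degree at most $p$, whose coefficients are moderate fields that depend only on what remains of the edge when the counter is forgotten.

\begin{lemma}  \label{l:counter}
If the errors on $\F^\sharp$ are polynomial in the counter, then the errors of the paths $a^\sharp$ differ by negligible fields from a coboundary on $\F$, which depends linearly on the coefficients.
\end{lemma}

\begin{proof}
The polynomials of an edge (4) depend only on $v$.  By subtracting a coboundary, we move its term $e^+([s'])$ to the following edge.  The four edges for a copy of $b$ with index $s$ then have total error $e_b([s])$, where the polynomial $e_b$ depends only on the edge $b$ of the gate graph.  The expansion of $b$ at position $l$ has error
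\[ \sum_{s\in S_l^+}e_b([s])+F_b^*\sum_{s\in S_l^-}e_{\bar b}([s]). \]
This is moderate, and independent of $l$ by \eqref{e:Prouhet}.  We take it as the error of $b$ and apply Proposition \ref{p:words}.
\end{proof}

Let $\Sigma$ be a machine whose edges are basic gates, links, tests, and copies of $\mu^{\pm1}$ on $|x_1|\leq\frac12$.  Suppose that some links are marked {\it up} and some {\it down}.  The {\it tower} of $\Sigma$ is the network made of copies of $\Sigma$ at the levels $k=0,1,2,\ldots$, in which the up links go from level $k$ to level $k+1$ and the down links from level $k+1$ to level $k$.

\begin{proposition}  \label{p:tower}
For every $\theta\in(0,1)$, there are a machine $F$ and a constant $C_1$ such that for small $\epsilon$, every $\epsilon$-perturbation of $F$ induces a perturbation of the tower of $\Sigma$ of size at most $C_1\theta^k\epsilon$ at level $k$.  The vertices at level $0$ are exposed, and their charts are the identity.
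\end{proposition}

\begin{proof}
{\it Step 1.  The machine.}  It consists of $\Sigma$ without the marked links, a {\it simulator}, and one {\it connecting edge} for each marked link.  The simulator executes a flowchart that is described by a table on its stacks.  Thus the graph of $F$ and the domains of its tests are fixed before the table and the parameters $p$, $d$, $N$ are chosen.

Let $\F_0$ be obtained from $F$ by writing each label as a product of gates and replacing each test by $Q^{cN}$, the test, and $Q^{-cN}$.  Two branches from a vertex share the first part, and two merges share the last.  By Lemma \ref{l:Q}, a point of a domain of $F$ stays bounded along the corresponding path and meets the test $a$, if there is one, in $B_a(1)$.  Let
\[ \F_1=\F_0^\sharp \textrm{ with counter } j, \qquad \F_2=\F_1^\sharp \textrm{ with counter } s. \]
We name a vertex of $\F_2$ by a triple $(j,\omega,s)$.  The string $\omega$ contains the vertex of $\F_0$, the phases, the commands, and the table.  The table lists the graph of $F$, the parameters, and the expressions for $Q$ and the words $W$.  We pad $j$, $\omega$, and $s$ to a common length $\ell\geq cN$.  For large $N$, the neighbours of a vertex can be computed in space proportional to $\ell$.  Indeed, this only involves expressions of size at most $C$ and arithmetic with integers less than $C\kappa^{-c}$.

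The simulator executes $\F_2$ as in Section \ref{sec:gates}, using Lemma \ref{l:elementary}.  Read from the bottom of the first stack to the bottom of the second, its tape is
\[ j,\quad \ell \textrm{ blanks},\quad \omega,\quad \ell\textrm{ blanks},\quad s, \]
with the tops of the stacks at $\omega$.  Together with $y=\kappa x$, formula \eqref{e:stacks} gives an affine chart for each vertex of $\F_2$.  A {\it left move} is a run that does not go beyond the top symbol of the blanks above $s$.  A {\it right move} does not go beyond the top symbol of the blanks above $j$.

By ($*$), the simulator can work by left and right moves alone.  It reads from $\omega$ what sort of edge comes next.  An edge (1), (3), or (4) for the counter $s$ is a computation with $(\omega,s)$, which is a right move.  Following such an edge for $j$, forwards or backwards, is a computation with $(j,\omega)$, which is a left move.  Any other edge changes only $\omega$ and $y$.  Its elementary operations are counted in $\omega$, and each of them empties at most one stack, so each is a left or a right move.

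If $v\to v'$ is an up link, then no edge of $F$ enters $v'$, so $v'$ gives rise to a start vertex of $\F_2$.  The simulator has an entry for this vertex.  The connecting edge goes from $v$ to that entry and is labelled by the chart of the start vertex.  If $v\to v'$ is a down link, the simulator has an exit for the stop vertex of $v$.  The connecting edge goes from that exit to $v'$ and is labelled by the inverse chart, on the image of the domain of the link.  There is no circularity here.  A chart is a product of halvings and pushes, and the simulator computes this product from the name of the vertex, so it need not be listed in the table.

For each vertex $v$ of $F$, let $h_v$ be the chart of the corresponding vertex of $\F_2$.  For each edge $a:v\to v'$ of $F$, we now have a path $w_a$ in the simulator with
\begin{equation}  \label{e:fixed}
F_{w_a}\circ h_v=h_{v'}\circ F_a \quad\textrm{on }K_a,
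\end{equation}
along which $h_v(K_a)$ stays in the interiors of the domains.

\smallskip\noindent
{\it Step 2.  The errors of a move.}  Give $F$ errors $e$ bounded by $1$.  We write $c_0$ for integers independent of $p$, $d$, $N$, and $\ell$.  During a move, the stacks hold at most $c_0\ell$ digits and no configuration is repeated.  After increasing $c_0$, the number of steps and the inverse derivatives are at most $C2^{c_0\ell}$, and so is the error of the move in the coordinate $x$.

Consider a left move, and replace the number $[s]$ in \eqref{e:stacks} by a complex variable $z$ with $|z|\leq 2^\ell$.  Because of the blanks, this displaces the points of the run by $O(4^{-\ell})$.  So they follow the same path in $F$, with the same effect on $y$.  The error of the move is therefore a holomorphic function of $z$ with the same bound.  Since $|[s]|<2$, its value at $[s]$ is given by its Taylor polynomial of degree $p$, up to $C2^{(c_0-p)\ell}$.  The coefficients do not depend on $s$.  The same holds for right moves and $j$.

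Hence the errors that $e$ produces on $\F_2$ have the form
\[ 2^{c_0\ell}\big(\alpha+\beta+O(2^{-p\ell})\big), \]
where $\alpha$ is polynomial in the counter $s$, and $\beta$ is polynomial in the counter $j$ in the same sense.  Both depend linearly on $e$.  The dependence of $\alpha$ on $j$ and of $\beta$ on $s$ is arbitrary.

\smallskip\noindent
{\it Step 3.  Cancellation.}  By Lemma \ref{l:counter} for $\F_2=\F_1^\sharp$, $\alpha$ contributes a coboundary plus negligible fields on $\F_1$.  Summing along moderate paths, we see that the same is true on $\F_0$.

Now consider $\beta$, and let $a$ be an edge of $\F_1$ along which the counter goes from $j$ to $j'$.  Along $a^\sharp$ this counter takes only the values $j$ and $j'$.  By ($*$), their pattern and everything else about $a^\sharp$ are determined by $a$ with the counter forgotten.  So the errors that $\beta$ produces on $\F_1$ are polynomial in the counter.  By Lemma \ref{l:counter} for $\F_1=\F_0^\sharp$, $\beta$ also contributes a coboundary plus negligible fields on $\F_0$.

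We sum along the paths of $\F_0$ that replace the edges of $F$.  Their lengths and inverse derivatives are at most $C\kappa^{-c}2^{c_0\ell}$.  We obtain fields $\xi_v(e)$, linear in $e$, such that for every edge $a:v\to v'$ of $F$,
\[ \sup_{K_a}\big\|h_v^*e_{w_a}-\xi_v+F_a^*\xi_{v'}\big\|\leq C\,2^{cN+c_0\ell}\big(2^{-dN}+2^{-p\ell}\big). \]
Now choose $p=c_0+1$.  This fixes $c$, which we take to be an integer.  Next choose $\ell=(c+1)N$ and $d>c+c_0(c+1)$.  The right side is at most $C2^{-N}$.  Finally, fix $N$ so large that this is less than $\theta/2$.

\smallskip\noindent
{\it Step 4.  Renormalisation.}  Write a perturbation of $F$ as $G_a=F_a+dF_a(e_a)$, and measure it by the supremum norm of $e$.  Define
\[ h_v^G=h_v\circ(\id-\xi_v(e)), \qquad (\mathscr RG)_a=(h_{v'}^G)^{-1}\circ G_{w_a}\circ h_v^G. \]
All compositions take place in the interiors of the domains, so $\mathscr R$ is a holomorphic map of Banach spaces near $F$.  It fixes $F$ by \eqref{e:fixed}, and its derivative at $F$ has norm less than $\theta/2$ by Step 3.  So if $G$ is close to $F$, all $\mathscr R^kG$ are defined and $\|\mathscr R^kG-F\|\leq\theta^k\|G-F\|$.

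By construction $G$ induces $\mathscr RG$, and hence $\mathscr R^kG$, by paths in the simulator.  We take the copy of $\Sigma$ in $\mathscr R^kG$ as level $k$.  An up link $v\to v'$ from level $k$ is realised in $\mathscr R^kG$ by the connecting edge, followed by the run from the start vertex to the vertex that corresponds to $v'$.  In the chart of $v'$, this map depends holomorphically on $\mathscr R^kG$ and is the identity when $\mathscr R^kG=F$.  So it is within $C_1\theta^k\epsilon$ of the identity.  Down links are treated in the same way.
\end{proof}

\section{Infinite networks}
\label{sec:infinite}

\noindent
Call a label {\it approximable} if it is a composition of finitely many time maps of holomorphic vector fields, each of which is a limit of polynomial fields near the trajectories involved.  Affine automorphisms are approximable.  By the proof of Lemma \ref{l:Q}, so is $x_i\mapsto 1/x_i$ on $\{\Re x_i\neq0\}$.  Call a countable network {\it computable} if an algorithm lists the finitely many edges at any given vertex and gives their domains and labels to any required precision.

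\begin{theorem}  \label{t:realisation}
Let $\mathscr N$ be a computable network with approximable labels.  Suppose that at each vertex, the domains of the outgoing edges are separable, and so are the images of the incoming edges.  Let $o$ be a vertex, and let $(\epsilon_a)$ be a computable family of positive rational numbers.

Then there are a machine $F$ and $\epsilon>0$ such that every $\epsilon$-perturbation of $F$ induces a perturbation of $\mathscr N$ of size less than $\epsilon_a$ on each edge $a$.  The vertex $o$ is exposed, and its chart is a fixed homothety $x\mapsto 2^{-N}x$.
\end{theorem}

\begin{proof}
Consider the polynomial fields whose local flows are limits of products of basic gates and gates $M^{\pm1}$, with $N$ allowed to vary.  By the product and commutator formulas for flows, they form a real Lie algebra.  It contains $t\partial_i$ and $tx_i\partial_k$ for $t\in\C$, $i\neq k$, and it contains $x_1^2\partial_1$.  So it contains $[t\partial_1,x_1^2\partial_1]=2tx_1\partial_1$, and hence all affine fields.  It is therefore invariant under $\mathrm{GL}_n(\C)$ and contains all quadratic fields.  Repeated brackets with $x_1^2\partial_1$ give $tx_1^k\partial_2$ and $tx_1^kx_2\partial_2$ for all $k$.  The linear conjugates of these shear and overshear fields span all polynomial fields \cite{AL1992}.  Thus approximable labels are limits of such products.

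At each vertex of $\mathscr N$, replace the outgoing edges by a tree of branches and the incoming edges by a tree of merges.  The tests come from the separating hyperplanes, conjugated by affine maps, and we give them slightly enlarged domains.  Approximate all other labels by products of gates, and reduce the tests by Lemma \ref{l:Q}.  In each product we may increase $N$ until Lemma \ref{l:elementary} applies, and we pass between different scales by halving and doubling.  The gates involving $q$ and $\zeta$ are not needed.

The result is a flowchart $\mathscr E$ of elementary operations, with positive tolerances on its edges, such that every perturbation of $\mathscr E$ within the tolerances induces a perturbation of $\mathscr N$ as required.  Each choice is subject to finitely many strict inequalities between computable quantities, so it can be made by exhaustive search.  Thus $\mathscr E$ and the tolerances are computable.

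Give $o$ the empty name.  Give the other vertices of $\mathscr E$ names so long that for each edge not adjacent to $o$, $2^{-k}$ is less than the tolerance, where $k$ is the length of the shorter name at its ends.  Let $\Sigma$ be a machine that executes $\mathscr E$, with the operations at $o$ built in.  Insert an up link after each push and a down link before each pop.  In the tower of $\Sigma$, the level then equals the total number of digits on the stacks.  Apply Proposition \ref{p:tower} with $\theta=2^{-10}$.

Consider the run for one edge of $\mathscr E$, with $k$ as above, and let $C$ denote constants independent of the edge.  One of the two names is present throughout, so the run stays at levels $m\geq k-C$.  It repeats no configuration, so it makes at most $C(m+1)2^m$ steps at level $m$.  There the coordinates of $y$ are contracted by a factor of at most $C\,64^m$, including the divisions used for additions.  So each such step displaces $y$ by at most $C\,64^m\theta^m\epsilon$.  The total displacement is at most
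\[ C\epsilon\sum_{m\geq \max(k-C,0)}(m+1)(128\,\theta)^m\leq C\epsilon\,2^{-k}. \]
For small $\epsilon$, the perturbed run stays in the domains, and the bound is less than the tolerance for all edges, including the finitely many at $o$.  The base vertex of $\Sigma$ is visited at level $0$ only when the current name is empty, so $o$ is exposed.
\end{proof}

\section{Non-wandering hypersurfaces}
\label{sec:hypersurface}

\noindent
Let
\[ P=\{|\Re x_1|\leq1,\ |\operatorname{Im}x_1|\leq1,\ |x_2|,\ldots,|x_n|\leq1\}, \]
and let $U_0$ be the interior of $\frac12P$.

\begin{theorem}  \label{t:network}
There are $\mathscr N$, $o$, and $(\epsilon_a)$ as in Theorem \ref{t:realisation} such that every perturbation of $\mathscr N$ of size less than $\epsilon_a$ on each edge $a$ admits a holomorphic submersion $u:U_0\to\C$ with the following properties.  We regard $U_0$ as a set at the vertex $o$.
\begin{enumerate}
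\item[(a)]  A point with $\Re u\leq0$ has an infinite forward orbit that never returns to $U_0$.  A point with $\Re u\geq0$ has an infinite backward orbit that never returns to $U_0$.
\item[(b)]  The set $\{\Re u=0\}$ is not empty.  Every neighbourhood of each of its points contains a point whose orbit returns to that neighbourhood.
\end{enumerate}
\end{theorem}

Put $P^+=P\cap\{\Re x_1\leq0\}$, $P^-=P\cap\{\Re x_1\geq0\}$, and $P^0=P^+\cap P^-$.  The signs refer to the direction of time.  Write $S[r]$ for the closed $r$-neighbourhood of a set $S$.  In this section, $c$ and the implied constants depend only on $n$.  The following lemma expresses the Cauchy integral in terms of compositions.

\begin{lemma}  \label{l:Cauchy}
For small $\delta>0$, there are at most $\delta^{-c}$ approximable embeddings $h_i^\pm$ of $P^\pm[3\delta]$ into $P^0[6\delta]\cap\{|x_2|>1\}$, computable from $\delta$, such that the following hold.
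\begin{enumerate}
\item[(a)]  Their first two derivatives and those of their inverses are at most $\delta^{-c}$.
\item[(b)]  Each image is separated by a real hyperplane from $\{|x_2|\leq1+3\delta\}$, and the images form a separable family together with any separable family of compact subsets of that set.
\item[(c)]  Every holomorphic field $e$ on $P^0[6\delta]$ with $\|e\|\leq\eta$ splits as $e=e^++e^-$ on $P^0[3\delta]$, with $e^\pm$ holomorphic on $P^\pm[3\delta]$ and
\[ \sum_i(h_i^\pm)^*e=-e^\pm+O(\delta\eta) \quad\textrm{on }P^\pm[3\delta]. \]
\end{enumerate}
\end{lemma}

\begin{proof}
The set $P^0[5\delta]$ is a product of plane convex sets.  Represent $e$ by the Cauchy integral over its distinguished boundary, with kernel $\mathcal K(x,y)$.  Let $e^\pm$ be the integral over the part where $\pm\Re y_1\geq0$.  For such $y$ and for $x\in P^\pm[4\delta]$, all $|x_i-y_i|\geq\delta$.  So there are Riemann sums with at most $\delta^{-c}$ nodes $y$ and weights $\lambda_y$, independent of $e$, such that
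\[ e^\pm(x)=\sum_y\lambda_y\mathcal K(x,y)e(y)+O(\delta\eta). \]
We choose the nodes of the two sums so that all their second coordinates, which lie on the circle of radius $1+5\delta$, are at least $\delta^c$ apart.

Let $g$ be translation by $(10,\ldots,10)$.  It maps $P[4\delta]$ into the polydisc $\Delta=\{|z_i-10|\leq2\}$.  Consider the $4^n$ maps $\sigma$ that act on each coordinate by one of $z$, $-z$, $1/z$, $-1/z$.  The polydiscs $\sigma(\Delta)$ are separable.  Also,
\begin{equation}  \label{e:affine}
\sum_\sigma\sigma^*Y=0 \quad\textrm{for every affine field } Y.
\end{equation}
Indeed, a sign change of the $i^\textrm{th}$ coordinate negates $\partial_i$ and $z_k\partial_i$ for $k\neq i$, and an inversion negates $z_i\partial_i$.

For a node $y$, choose functions $\chi_i$ on the convex set $P^\pm[4\delta]$, bounded by $\delta^{-c}$, with $\partial\chi_i/\partial x_i=\lambda_y\mathcal K(\cdot,y)$.  If $\sigma$ is linear, with diagonal entries $\sigma_i=\pm1$, let $\xi_\sigma=2^{-n}\sum\sigma_i\chi_i\partial_i$.  Otherwise let $\xi_\sigma=0$.  Summing over the linear $\sigma$, we get
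\begin{equation}  \label{e:kernel}
\sum_\sigma d\xi_\sigma\circ\sigma=\lambda_y\mathcal K(\cdot,y)\,\id.
\end{equation}
Let $\rho$ be a high power of $\delta$.  Our embeddings are
\[ h_{y,\sigma}=y+\rho\,\sigma\circ g\circ\exp(\rho\,\xi_\sigma). \]
The field $\tilde e(z)=\rho^{-1}e(y+\rho z)$ is affine up to $O(\rho\delta^{-2}\eta)$.  So by \eqref{e:affine}, $\sum(\sigma\circ g)^*\tilde e=O(\rho\delta^{-2}\eta)$.  For linear $\sigma$, we have $(\sigma\circ g)^*\tilde e=\rho^{-1}\sigma e(y)+O(\delta^{-1}\eta)$.  Pulling back by the flow adds $-d\xi_\sigma(\sigma e(y))+O(\rho\delta^{-c}\eta)$.  By \eqref{e:kernel},
\[ \sum_\sigma h_{y,\sigma}^*e=-\lambda_y\mathcal K(\cdot,y)e(y)+O(\rho\delta^{-c}\eta), \]
with $c$ independent of $\rho$.  Summing over the nodes gives (c) if $\rho$ is a sufficiently high power of $\delta$.  The images belonging to $y$ lie within $12\rho$ of $y$.  A line in the $x_2$-plane, parallel to the tangent to the circle at $y_2$, then cuts them off from all other images and from $\{|x_2|\leq 1+3\delta\}$.  This gives (b), and (a) is clear.
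\end{proof}

\begin{proof}[Proof of Theorem \ref{t:network}]
Let $\delta_k=10^{-k}\delta_0$ and $\eta_k=\delta_k^{c_1}$.  We first choose the integer $c_1$ large, and then the rational number $\delta_0$ small.

\smallskip\noindent
{\it Step 1.  The network.}  The vertices are $v_k$, $k\in\Z$, and $o=v_0$.  For each $k\geq0$, let $h_1^\pm,\ldots,h^\pm_{r_\pm}$ be given by Lemma \ref{l:Cauchy} for $\delta=\delta_k$.  We introduce the following edges, each with $\epsilon_a=\eta_k^2$.
\[ \begin{array}{lll}
\textrm{edge} & \textrm{label} & \textrm{domain} \\[2pt]
v_k\to v_{-k} & h_1^+ & P^+[\delta] \\
v_{-k-1}\to v_{-k} & h_1^- & P^-[\delta] \\
v_k\to v_{-k} & h_{i+1}^\pm\circ(h_i^\pm)^{-1},\ i<r_\pm \quad & h_i^\pm(P^\pm[2\delta]) \\
v_k\to v_{k+1} & (h^+_{r_+})^{-1} & h^+_{r_+}(P^+[2\delta]) \\
v_k\to v_{-k} & (h^-_{r_-})^{-1} & h^-_{r_-}(P^-[2\delta]) \\
v_k\to v_{-k} & x\mapsto x-8\delta\ee_1 & P^0[\delta]+4\delta\ee_1
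\end{array} \]
We call the last one the {\it return edge}.  Its domain lies in $\{\Re x_1\geq3\delta\}$ and is thus separated from $P^+[\delta]$.  Its image is likewise separated from $P^-[2\delta]$.  By Lemma \ref{l:Cauchy}(b), the hypotheses of Theorem \ref{t:realisation} hold.

We define paths
\[ \Theta_k:v_{-k}\to v_k, \qquad A_k^+:v_k\to v_{k+1}, \qquad A_k^-:v_{-k-1}\to v_{-k} \]
by induction.  The path $\Theta_0$ is empty.  The path $A_k^\pm$ consists of the edges labelled
\[ h_1^\pm,\quad h_2^\pm\circ(h_1^\pm)^{-1},\quad\ldots,\quad (h_{r_\pm}^\pm)^{-1}, \]
with a copy of $\Theta_k$ between any two consecutive ones.  The path $\Theta_{k+1}$ is $A_k^-$, followed by $\Theta_k$, followed by $A_k^+$.  All these paths are labelled by the identity.  Now fix a perturbation and use the same symbols for their perturbed labels.

\smallskip\noindent
{\it Step 2.  $\Theta_k$ is defined on $P^0[6\delta_k]$, and $\|\Theta_k-\id\|\leq\eta_k$ there.}  This is trivial for $k=0$.  Assume it for $k$, drop the index from $\delta$ and $\eta$, and put $e=\Theta_k-\id$.  By Lemma \ref{l:Cauchy}(a),
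\[ (h_i^\pm)^{-1}\circ\Theta_k\circ h_i^\pm=\id+(h_i^\pm)^*e+O(\delta^{-c}\eta^2). \]
The perturbations of the new edges also contribute $O(\delta^{-c}\eta^2)$.  We compose at most $\delta^{-c}$ such maps, and the total displacement is at most $\delta^{-c}\eta$.  For large $c_1$ this is less than $\delta^3$.  So $A_k^\pm$ is defined on $P^\pm[\delta]$, and by Lemma \ref{l:Cauchy}(c) and the Cauchy estimates,
\begin{equation}  \label{e:A}
A_k^\pm=\id-e^\pm+O(\delta\eta+\delta^{-c}\eta^2), \qquad \|A_k^\pm-\id\|\leq\delta^3.
\end{equation}
Since $6\delta_{k+1}=0.6\,\delta$, the map $\Theta_{k+1}=A_k^+\circ\Theta_k\circ A_k^-$ is defined on $P^0[6\delta_{k+1}]$.  The terms $-e^+$, $e$, $-e^-$ cancel, so
\[ \Theta_{k+1}-\id=O(\delta\eta+\delta^{-c}\eta^2)=O(\delta\eta). \]
If $\delta_0$ is small, this is at most $10^{-c_1}\eta=\eta_{k+1}$.

\smallskip\noindent
{\it Step 3.  The function $u$.}  By \eqref{e:A}, $A_k^\pm-\id$ has Lipschitz constant at most $10\delta_k^2$ on the convex set $P^\pm[0.9\,\delta_k]$.  So $A_k^+$ is injective there, and its inverse maps $P^+[6\delta_{k+1}]$ into $P^+[0.7\,\delta_k]$.  Define maps $\phi_k^\pm$ on $P^\pm[6\delta_k]$ by
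\[ \phi_0^\pm=\id, \qquad \phi_{k+1}^+=\phi_k^+\circ(A_k^+)^{-1}, \qquad \phi_{k+1}^-=\phi_k^-\circ A_k^-. \]
Thus the point $\phi_k^+(z)$ at $o$ is carried to the point $z$ at $v_k$, and the point $z$ at $v_{-k}$ is carried to $\phi_k^-(z)$ at $o$.  By induction, $\phi_k^-=\phi_k^+\circ\Theta_k$ on $P^0[5\delta_k]$.

The maps $\phi_k^\pm-\id$ have norm and Lipschitz constant $O(\delta_0^2)$, and they converge uniformly on $P^\pm$.  By Step 2, the two limits agree on $P^0$.  So the limits of $\phi_k^\pm$ form a continuous map $\phi$ on $P$, which is holomorphic in the interior by Morera's theorem.  Since $\phi-\id$ is small and has a small Lipschitz constant, $\phi$ is injective and maps an open subset of $P$ onto $U_0$.  Let $u$ be the first coordinate of $\phi^{-1}$.  It vanishes at $\phi(0)\in U_0$.

\smallskip\noindent
{\it Step 4.  The orbits.}  Let $z\in P^+$.  By \eqref{e:A}, the points
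\[ z_k=\lim_{m\to\infty}(A_k^+)^{-1}\circ\cdots\circ(A_m^+)^{-1}(z) \]
lie in $P^+[\delta_k]$.  We have $z_0=\phi(z)$ and $A_k^+(z_k)=z_{k+1}$.  So $\phi(z)$ follows the infinite path $A_0^+A_1^+\cdots$.  After the start, it visits $o$ only during copies of the paths $\Theta_k$ that begin at points with $|x_2|>1$.  Such a copy, beginning at $x$, visits $o$ once at $\phi_k^-(x)$.  Its other visits occur during copies of $\Theta_m$, $m<k$, that again begin at points with $|x_2|>1$.  By induction, all these visits have $|x_2|>\frac34$, so they miss $U_0$.

In the same way, for $z\in P^-$ the points $\lim_m A_k^-\circ\cdots\circ A_m^-(z)$ give a backward orbit of $\phi(z)$ along $\cdots A_1^-A_0^-$ that misses $U_0$.  This proves (a).

Let $z\in P^0$.  The point $\phi_k^+(z+4\delta_k\ee_1)$ is carried to $v_k$, takes the return edge, and comes back to $o$ at $\phi_k^-(z')$, where $\|z'-z\|\leq5\delta_k$.  Both points converge to $\phi(z)$ as $k\to\infty$.  This proves (b).
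\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Apply Theorem \ref{t:realisation} to the network of Theorem \ref{t:network}, and let $\mathscr U$ be the dense open set that Lemma \ref{l:implant} gives for the resulting $F$ and $\epsilon$.  Let $f\in\mathscr U$.  All $g$ in a neighbourhood $V$ of $f$ contain an $\epsilon$-perturbation of $F$ with the same embeddings $\psi_v$.  Let $K$ be the union of their images.  Let $U$ be the image in $X$ of the set $U_0$ at $o$.  It does not depend on $g$.  An orbit in the induced perturbation of $\mathscr N$ gives an orbit of $g$ in $K$.  Since $o$ is exposed, the latter meets $U$ only when the former meets $U_0$ at $o$.  We transfer $u$ to $U$, and (b) follows from Theorem \ref{t:network}(a).

(a)  By (b) and Montel's theorem, the points with $\Re u\neq0$ lie outside $\Omega_g$ and outside $J_g$.  Let $\Re u(x)=0$.  By Theorem \ref{t:network}(b), there are $x_k\to x$ and $t_k\geq1$ with $g^{t_k}(x_k)\to x$, so $x\in\Omega_g$.  If the forward iterates of $g$ were normal near $x$, then $g^{t_k}(x)\to x$ along a subsequence, contrary to (b).  So $x\in J_g^+$.  The same argument for $g^{-1}$ gives $x\in J_g^-$.

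(c)  For each member $O$ of a countable basis of the topology of $X$, let $\mathscr U_O$ be the open set of automorphisms with an iterate that contains an $\epsilon$-perturbation of $F$ with all sets $\psi_v(B)$ in $O$.  If $f\in\mathscr U_O$, then $O$ meets $J_f\setminus J_f^*$, by (a) and (b) applied to the iterate.  A generic $f$ lies on the boundary of no $\mathscr U_O$.

For generic $f$, any point of $J_f^*$ can be made periodic, with an orbit that leaves any given compact set, by an arbitrarily small perturbation of $f$ \cite[Corollary 1, Theorem 7(b), and Lemma 6]{AL2023}.  So if $O$ meets $J_f^*$, Lemma \ref{l:implant} shows that $f$ lies in the closure of $\mathscr U_O$, and hence in $\mathscr U_O$.  Thus the closed set $J_f^*$ has no interior in $J_f$.
\end{proof}

\section{Closing lemmas:  Consequences and open problems}
\label{sec:closing}

\noindent
A point $x$ fails to be tame for $f$, in the sense of \cite{AL2020}, when the following two conditions hold.  First, there is a compact set that contains the forward or the backward $g$-orbit of $x'$ for each $(x',g)$ near $(x,f)$.  Second, there is no compact set that contains all the forward orbits, or all the backward orbits, for $(x',g)$ in some neighbourhood of $(x,f)$.  By Theorem \ref{t:main}(a) and (b), both conditions hold on $\{\Re u=0\}$.  We can now answer the questions in \cite[Section 8]{AL2023}.

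\begin{corollary}
Let $X$ be a Stein manifold with the density property.  For every $f$ in a dense open subset of $\Aut\,X$, the following hold.
\begin{enumerate}
\item[(a)]  $f$ has non-wandering points that are not tame.
\item[(b)]  The closing lemma fails at $f$, even if the periodic point is only required to be near the given non-wandering point.
\item[(c)]  The closure of the set of periodic points of $f$ does not contain $J_f\cap\Omega_f$.  In particular, $J_f^*\neq J_f$, and $f$ is not chaotic on $J_f$.
\end{enumerate}
Hence the generic closing lemma, the generic density theorem, and the six equivalent statements of \cite[Theorem 9]{AL2023} are all false for $X$.
\end{corollary}

\begin{remark}
Two questions about a generic automorphism $f$ remain.  We do not know whether attracting or repelling periodic points can accumulate at a point of $J_f\setminus J_f^*$.  Also, the parts of $J_f\setminus J_f^*$ that we have constructed are foliated by complex hypersurfaces.  We do not know whether every point of $J_f\setminus J_f^*$ lies on a germ of a complex hypersurface contained in $J_f$.
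\end{remark}

\end{document}
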